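# Common zeros of automorphic $L$-functions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Two different primitive $L$-functions are expected to have only finitely many non-trivial zeros in common. Let $\Pi$ be a cuspidal automorphic representation of $GL(d)$ over $\mathbb Q$ with unitary central character, and let $g$ be a holomorphic newform of any weight, level and character. We write $N(T;\Pi,g)$ for the number of distinct zeros $\rho$ of $L(s,\Pi)$ with
$$
T\le \operatorname{Im}\rho\le 2T\qquad\text{and}\qquad L(\rho,g)\ne0 .
$$
Unless the two $L$-functions coincide, one expects that $N(T;\Pi,g)\sim\frac d{2\pi}T\log T$.

Most of what is known compares orders of vanishing. Under orthogonality and zero-density hypotheses, Bombieri and Perelli [3] showed that the zeros of two $L$-functions of equal degree differ, as multisets, in $\gg T\log T$ elements. Raghunathan [15] and Booker [4] showed that various quotients of $L$-functions have infinitely many poles. Such results allow every zero of one function to be a zero of the other, with a different multiplicity.

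Non-vanishing results have mainly been obtained when the function being evaluated has degree one, as in the work of Conrey, Ghosh and Gonek [5] and of Banks and Loftus [2]. Recently Banks [1] proved unconditionally that, for $d\ge2$, a Dirichlet $L$-function is non-zero at $\gg T^{1/2}$ of the zeros of $L(s,\Pi)$ up to height $T$. He points out that his method does not extend to the values of an $L$-function of higher degree.

Here we treat degree two, and obtain the expected order of magnitude for every $\Pi$. By GRH we mean the Riemann Hypothesis for the $L$-functions named in a statement, and for no others.

**Corollary A.** *Assume GRH, and let $f$ and $g$ be distinct normalized holomorphic newforms. Then a positive proportion of the zeros of $L(s,f)$ are not zeros of $L(s,g)$. In particular, this holds for the $L$-functions of two non-isogenous elliptic curves over $\mathbb Q$.*

**Corollary B.** *Assume GRH, and fix a real number $\tau\neq0$. For a positive proportion of the zeros $\rho$ of $L(s,g)$ we have $L(\rho+i\tau,g)\ne0$.*

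Both are cases of the following result.

**Theorem.** *Assume GRH, and suppose that $L(s,\Pi)\ne L(s,g)$. Then for all large $T$,*
$$
N(T;\Pi,g)\gg_{\Pi,g}T\log T .
$$

We know of no earlier positive proportion result of this kind in which both degrees exceed one. The proportion obtained is very small, and the conjectured asymptotic remains open.

To describe the proof we need some notation. Put $F(s)=L(s,\Pi)$, $G(s)=L(s,g)=\sum\lambda(n)n^{-s}$, $1/G(s)=\sum\mu_g(n)n^{-s}$ and $\mathcal L=\log T$. Implied constants may depend on $\Pi$ and $g$.

Let $b_n$ be proportional to $1/(n\log^2(n+1))$, with $\sum b_n=\frac12$. Let $\varphi$ be the convolution of the indicator function of $[-\frac32,\frac32]$ with the uniform probability measures on all the intervals $[-b_n,b_n]$. Thus $\varphi$ is smooth and even, equals $1$ on $[-1,1]$, and vanishes outside $[-2,2]$. For $0<\epsilon\le2$ define
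$$
G_\epsilon(s)=\sum_n\frac{\lambda(n)}{n^s}\varphi\Big(\frac{\log n}{\epsilon\mathcal L}\Big),\quad
M_\epsilon(s)=\sum_n\frac{\mu_g(n)}{n^s}\varphi\Big(\frac{\log n}{\epsilon\mathcal L}\Big),\quad
W_\epsilon(s)=\sum_n\frac{\lambda(n)}{n^s}\varphi\Big(\frac{\log (n/T)}{\epsilon\mathcal L}\Big).
$$
Put $\Delta=T/\mathcal L$ and $\omega(s)=\exp((s-\frac12-iT)^2/\Delta^2)$. Then $d\nu=\omega(\frac12+it)\,dt/(\sqrt\pi\Delta)$ is a probability measure, and
$$
\int y^{-it}\,d\nu=y^{-iT}\exp(-\tfrac14\Delta^2\log^2y).\tag{1}
$$
We write $\mathbb E$ for $\int_{T/2}^{2T}d\nu$. The remaining $t$ contribute less than any power of $T$ to each of our integrals, and we discard or restore them freely.

We shall show that the sum of $G\overline{W_\epsilon}|M_\epsilon|^2$ over the zeros of $F$ is large. This leads to a mean value involving $F'/F$ and a Dirichlet polynomial of length $T^{1+4\epsilon}$, which is too long for the off-diagonal terms to be ignored. We split this mean value in two. One part is a bilinear form in shifted coefficients of $g$, of the kind studied by Pitt [14]. We cannot evaluate the other part for any given $\epsilon$. It is, however, the inner product of one fixed function with a function $Y_\epsilon$, and the $Y_\epsilon$ are nearly orthogonal as $\epsilon$ varies. So it is small for some $\epsilon$, which is enough.

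Sums of approximate functional equations over the zeros of a modular $L$-function were used by Milinovich and Ng [13] to detect simple zeros. The use of conditional upper bounds just outside the range of an asymptotic formula is due to Soundararajan and Young [20]. The upper bound that we need is our main Proposition.

**Proposition.** *Assume the Riemann Hypothesis for $G$, and put $\eta=10^{-5}$. There are functions $A(t)>0$ and $R(t)\ge1$ on $[T/2,2T]$, with $\mathbb E R^{16}\ll1$, having the following properties. Write $s=\frac12+it+z/\mathcal L$. If $|\operatorname{Re}z|\le10$ then*
$$
G(s)\ll R(t)A(t)\exp(25|z|^{1-\eta}).\tag{2}
$$
*If $|z|\le10$ and $0<\epsilon\le2$ then*
$$
|G_\epsilon(s)|+|W_\epsilon(s)|\ll_\epsilon R(t)A(t),\qquad M_\epsilon(s)\ll_\epsilon R(t)/A(t).\tag{3}
$$

The proof uses two devices of Soundararajan [18]: the zeros may be discarded by positivity when only an upper bound is wanted, and high moments show that short sums over primes are rarely large. We combine these with a contour depending on $t$, as in Maier and Montgomery [12] and Soundararajan [19]. Conditional bounds for high moments with no logarithmic loss go back to Harper [7].

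*Proof of Corollaries A and B.* For Corollary A, take $\Pi$ to be the representation generated by $f$. The statement on elliptic curves follows from modularity and Faltings's isogeny theorem. For Corollary B, twist the representation generated by $g$ by $|\det|^{-i\tau}$, so that $F(s)=G(s-i\tau)$. Here $F\ne G$, since $p^{i\tau}=1$ for at most one prime $p$, while $\lambda(p)\ne0$ for infinitely many. $\square$

## 2. Proof of the main Proposition

We first recall some standard facts (see Chapter 5 of [9] and §2 of [1]). Write $-F'/F=\sum\Lambda_F(n)n^{-s}$. With $c_d=1/(d^2+1)$, and $n$ running over prime powers, we have
$$
|\Lambda_F(n)|\le d\,n^{1/2-c_d}\Lambda(n),\qquad \sum_{n\le x}\frac{|\Lambda_F(n)|^2}{\Lambda(n)}\ll x.\tag{4}
$$
The completed function $\gamma_F(s)F(s)$ has order one, and is entire unless $F$ is a shift of $\zeta$. Its value at $1-\bar s$ is the conjugate of its value at $s$, times a constant of modulus one. The trivial zeros lie in $\operatorname{Re}s<\frac12$. For $t\asymp T$ and bounded $\sigma$ we have $\gamma_F'/\gamma_F(\sigma+it)=\frac d2\mathcal L+O(1)$. On GRH, the Hadamard factorization therefore gives, for $s=\frac12+\alpha+it$ with $0<\alpha\le4$,
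$$
\sum_\rho\frac{\alpha}{|s-\rho|^2}=\operatorname{Re}\frac{F'}F(s)+O(\mathcal L).\tag{5}
$$
All this applies to $G$, with $d=2$. In addition, Deligne's theorem gives $|\Lambda_G(n)|\le2\Lambda(n)$, and bounds $\lambda$ and $\mu_g$ by the divisor function.

**Lemma 1.** *Assume GRH. Let $s=\frac12+\alpha+it$ with $t\asymp T$ and $0<\alpha\le4$. Let $2\le x\le T$ with $\alpha\log x\ge1$, and put $w_x(n)=\min(1,\log(x^2/n)/\log x)$. Then*
$$
\frac{F'}F(s)\ll\Big|\sum_{n\le x^2}\frac{\Lambda_F(n)w_x(n)}{n^s}\Big|+x^{-\alpha}\mathcal L,
$$
*and likewise for $G$.*

*Proof.* We follow Selberg [16]. The sum over $n$ equals
$$
\frac1{2\pi i\log x}\int_{(2)}-\frac{F'}F(s+z)\frac{x^{2z}-x^z}{z^2}\,dz .
$$
Move the line to the left. The residue at $0$ is $-F'/F(s)$. The trivial zeros and a possible pole of $F$ contribute $O(x^{-\alpha})$. By (5), the non-trivial zeros contribute at most
$$
\frac{2x^{-\alpha}}{\alpha\log x}\sum_\rho\frac\alpha{|s-\rho|^2}\le2x^{-\alpha}\Big(\Big|\frac{F'}F(s)\Big|+O(\mathcal L)\Big).
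$$
Since $2x^{-\alpha}\le2/e<1$, the lemma follows. $\square$

Suppose that $c(n)$ is supported on prime powers $n\le y$, and that $y^k\le\sqrt T$. By (1),
$$
\mathbb E\Big|\sum_nc(n)n^{-it}\Big|^{2k}\ll\mathbf E\Big|\sum_pX_p\Big|^{2k},\qquad X_p=\sum_{j\ge1}c(p^j)\theta_p^{\,j},\tag{6}
$$
where $\mathbf E$ is the expectation over independent $\theta_p$, uniformly distributed on the unit circle.

Next, put $\kappa(z)=\prod_n\frac{\sinh b_nz}{b_nz}$, $\Phi(z)=\kappa(z)e^{3z/2}/z$ and $\Psi(z)=2\kappa(z)\sinh(\frac32z)/z$. For $n\ge1$, Laplace inversion gives
$$
\varphi\Big(\frac{\log n}{\epsilon\mathcal L}\Big)=\frac1{2\pi i}\int n^{-z/\mathcal L}\,\epsilon\Phi(\epsilon z)\,dz,\qquad
\varphi\Big(\frac{\log (n/T)}{\epsilon\mathcal L}\Big)=\frac1{2\pi i}\int n^{-z/\mathcal L}e^z\,\epsilon\Psi(\epsilon z)\,dz.\tag{7}
$$
The first integral is over any vertical line in $\operatorname{Re}z>0$, and the second over any vertical line. Since $|w^{-1}\sinh w|\le e^{|\operatorname{Re}w|}\min(1,|w|^{-1})$, there is a constant $c>0$ with
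$$
|z\Phi(z)|+|\Psi(z)|\ll\exp\Big(2|\operatorname{Re}z|-\frac{c|z|}{\log^2(|z|+2)}\Big).\tag{8}
$$

We now prove the Proposition. Let $u_0$ be a large constant, and let $u$ run over the powers of two in $[u_0,2\mathcal L]$. Call $u$ *bad* for $t$ if $|G'/G(\frac12+it+z/\mathcal L)|>\mathcal Lu^{-\eta}$ at some point of the box
$$
u\le\operatorname{Re}z\le2u,\qquad|\operatorname{Im}z|\le4u^2 .
$$
Apply Lemma 1 with $\log x=2\eta\mathcal L(\log u)/u$, so that $x^{-\alpha}\le u^{-2\eta}$ throughout the box. If $u$ is bad, then the polynomial $P$ of that lemma exceeds $\mathcal Lu^{-2\eta}$ in modulus somewhere in the box.

Take $k=\lfloor u/(8\eta\log u)\rfloor$, so that $x^{2k}\le\sqrt T$. For $\operatorname{Re}z\ge u/2$, the variables in (6) satisfy
$$
\sum_p\sup|X_p|^2\ll\sum_p\frac{\log^2p}{p^{1+u/\mathcal L}}\ll\Big(\frac{\mathcal L}u\Big)^2 .
$$
Hoeffding's inequality now gives $\mathbb E|P(\frac12+it+z/\mathcal L)|^{2k}\le(Ck)^k(\mathcal L/u)^{2k}$. The value of $|P|^{2k}$ at any $z$ is at most its average over the disc of radius $u/2$ about $z$, and the union of these discs has area $O(u^3)$. Hence the $t$ for which $u$ is bad have $\nu$-measure
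$$
\ll u\,(Cku^{4\eta-2})^k\ll u^{1-k/2}\ll\exp(-u/(20\eta)).
$$

Let $V=V(t)$ be the least power of two that is at least $u_0$ and exceeds every bad $u$. No $u\ge\mathcal L$ is bad, so $V\le2\mathcal L$. The last estimate gives $\mathbb E\exp(V/(50\eta))\ll1$. We put
$$
R(t)=e^{17V},\qquad A(t)=|G(\tfrac12+it+V/\mathcal L)|,
$$
so that $\mathbb ER^{16}\ll1$.

Let $\Omega$ be the region $\operatorname{Re}z\ge V+|\operatorname{Im}z|^{1/2}$. In $\Omega$ we have $|G'/G(\frac12+it+z/\mathcal L)|\le2\mathcal L(\operatorname{Re}z)^{-\eta}$. This follows from the definition of $V$ when $\operatorname{Re}z\le2\mathcal L$, and from the Dirichlet series otherwise. Given $z\in\Omega$, integrate along the segments joining $V$, $2|z|$, $2|z|+i\operatorname{Im}z$ and $z$. We find that $\log|G|$ differs from $\log A(t)$ by at most $12|z|^{1-\eta}$. At the boundary point $z=V+|y|^{1/2}+iy$ this gives
$$
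\big(|G(\tfrac12+it+z/\mathcal L)|/A(t)\big)^{\pm1}\ll\exp(12V+24|y|^{1-\eta}).\tag{9}
$$

To prove (2), put $y=\operatorname{Im}z$, and suppose first that $|y|\le\mathcal L^2$. The modulus of $\gamma_GG$ is an even function of $\sigma-\frac12$. It increases for $\sigma\ge\frac12$, because every zero contributes positively to its logarithmic derivative. We may therefore move horizontally to the boundary of $\Omega$, losing only the ratio of the gamma factors, which is $O(\exp(V+|y|^{1/2}))$. Thus (2) follows from (9). For $|y|>\mathcal L^2$ it follows from the convexity bound, since comparison with $z=2\mathcal L$ gives $A(t)\gg e^{-\mathcal L}$.

To prove (3) at a point $z_0$, use (7) to write each polynomial as an integral of $G(\frac12+it+z/\mathcal L)^{\pm1}$ against its kernel, evaluated at $z-z_0$. Deform the contour to the boundary of $\Omega$. No poles are crossed. By (8), the kernels there are
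$$
\ll_\epsilon\exp\big(5V+5|y|^{1/2}-c_\epsilon|y|/\log^2(|y|+2)\big)
$$
with $c_\epsilon>0$. Together with (9) this gives (3), and the Proposition is proved. $\square$

We also record a bound for $F$. Put $D(s)=\sum\Lambda_F(n)n^{-s}\varphi(\log n/2\mathcal L)$. Then, uniformly for $|y|\le\mathcal L$,
$$
\mathbb E\Big|\frac{F'}F\Big(\frac12+\frac8{\mathcal L}+it+iy\Big)\Big|^4\ll\mathcal L^4,\qquad\mathbb E|D(\tfrac12+it)|^4\ll\mathcal L^4.\tag{10}
$$
For the first bound use Lemma 1 with $x=T^{1/8}$, and then (6). By (4) we have $X_p\ll\mathcal L$ and $\sum\mathbf E|X_p|^2\ll\mathcal L^2$, which gives $\mathbf E|\sum X_p|^4\ll\mathcal L^4$.

For the second, express $D$ by (7) and move to the line $\operatorname{Re}z=8$. By (8), a possible pole and the range $|\operatorname{Im}z|>\mathcal L^2$ contribute $O(1)$. Minkowski's inequality and the first bound handle the rest.

## 3. Proof of the Theorem

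For $P=\sum a_nn^{-s}$ and $Q=\sum a'_nn^{-s}$ we write
$$
\langle P,Q\rangle=\int P(\tfrac12+it)\overline{Q(\tfrac12+it)}\,d\nu,\qquad[P,Q]=\sum_n\frac{a_n\overline{a'_n}}n .
$$
The first notation is also used for arbitrary functions in $L^2(\nu)$. We begin with the diagonal terms.

**Lemma 2.** *Let $(e_i)$ and $(e'_j)$ be fixed finite sequences of signs $\pm1$, each with sum zero. Let $\operatorname{Re}z_i\ge0$ and $\operatorname{Re}w_j\ge1$, and put*
$$
P(s)=\prod_iG(s+z_i/\mathcal L)^{e_i},\qquad Q(s)=\prod_jG(s+\overline{w_j}/\mathcal L)^{e'_j}.
$$
*As $T\to\infty$ with the $z_i$ and $w_j$ fixed,*
$$
[P,Q]\to\prod_{i,j}(z_i+w_j)^{-e_ie'_j},\qquad\frac1{\mathcal L}\Big[\frac{F'}FP,Q\Big]\to0 .
$$
*Uniformly in $T$, both quantities are $O(B)$, where $B$ is a fixed power of $2+\sum|z_i|+\sum|w_j|$.*

*Proof.* We use two consequences of Rankin–Selberg theory and of Shahidi's non-vanishing theorem [17]. First, $\sum_{p\le x}|\lambda(p)|^2\log p\sim x$. Second, since $F\ne G$, the function $L(s,\Pi\times\bar g)$ is holomorphic and non-zero at $s=1$. By (4), this implies that $\sum_p\Lambda_F(p)\overline{\lambda(p)}p^{-s}$ stays bounded as $s\to1$ in $\operatorname{Re}s>1$.

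We have $[P,Q]=\prod_pE_p$, where
$$
E_p=1+|\lambda(p)|^2\sum_{i,j}e_ie'_j\,p^{-1-(z_i+w_j)/\mathcal L}+O(p^{-2}).
$$
Since the signs sum to zero, $E_p\to1$ for each fixed $p$. For $\operatorname{Re}w\ge1$ put
$$
S(w)=\sum_p\frac{|\lambda(p)|^2}p\big(p^{-w/\mathcal L}-p^{-1/\mathcal L}\big).
$$
Splitting the sum at $T^{1/|w|}$ and $T$ gives $S(w)\ll\log(2+|w|)$. For fixed $w$, partial summation gives
$$
S(w)\to\int_0^\infty(e^{-wv}-e^{-v})\frac{dv}v=-\log w .
$$
Now $[P,Q]$ is $\exp(\sum e_ie'_jS(z_i+w_j))$ times a product of factors $1+O(p^{-2})$, each of which tends to $1$. This proves both assertions about $[P,Q]$. It also shows that $\prod_{p'\ne p}E_{p'}=[P,Q]+O(B/p)$.

Next, $-[PF'/F,Q]=\sum_pN_p\prod_{p'\ne p}E_{p'}$, where by (4)
$$
N_p=\sum_{k\ge1,\ l\ge0}\frac{\Lambda_F(p^k)a_{p^l}\overline{a'_{p^{k+l}}}}{p^{k+l}}
=\sum_je'_j\frac{\Lambda_F(p)\overline{\lambda(p)}}{p^{1+w_j/\mathcal L}}+O(p^{-1-c_d}).
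$$
Hence
$$
-\Big[\frac{F'}FP,Q\Big]=[P,Q]\sum_je'_j\sum_p\frac{\Lambda_F(p)\overline{\lambda(p)}}{p^{1+w_j/\mathcal L}}+O(B).
$$
The sum over $p$ is always $O(\mathcal L)$, by (4), and it is $O(1)$ when $w_j$ is fixed. $\square$

By (7), (8) and dominated convergence, Lemma 2 may be integrated to evaluate diagonal terms for products of our polynomials. The next lemma, which is proved in §4, deals with the off-diagonal terms.

**Lemma 3.** *There is an absolute constant $0<\delta<\frac1{100}$ such that the following hold for fixed $0<\epsilon,\epsilon'\le\delta/14$.*

(i) *Let $P$ and $Q$ have length at most $T^{3\delta}$ and coefficients $\ll T^{o(1)}$. If $Z$ is $G_2$ or $W_{\epsilon'}$, then*
$$
\langle ZP,W_\epsilon Q\rangle=[ZP,W_\epsilon Q]+o(1).
$$

(ii) *Let $P$ have coefficients $\alpha_m\ll T^{o(1)}$, supported on $T^{14\epsilon}<m\le T^{4\delta}$. Let $Q$ have length at most $T^9$, and coefficients $\beta_n$ with $\sum_{n\le x}|\beta_n|^2\ll xT^{o(1)}$ for all $x$. Then*
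$$
\langle PQ,W_\epsilon M_\epsilon\rangle=[PQ,W_\epsilon M_\epsilon]+o(1).
$$

From now on $\epsilon\le\delta/14$, and we abbreviate $M_\epsilon$ and $W_\epsilon$ to $M$ and $W$. Put $s'=1-\bar s$, and define the entire function
$$
H(s)=G(s)M(s)\overline{W(s')M(s')}.
$$
It vanishes at every zero of $G$. The Proposition shows that
$$
H(\tfrac12+it+z/\mathcal L)\ll_\epsilon R(t)^4\qquad(|z|\le10).\tag{11}
$$

**Lemma 4.** *With $\rho$ running over the non-trivial zeros of $F$, counted with multiplicity,*
$$
\frac{2\sqrt\pi}\Delta\sum_\rho\omega(\rho)H(\rho)=d\mathcal L\,\langle G_2M,WM\rangle-2\operatorname{Re}\langle DG_2M,WM\rangle+O_\epsilon(1).
$$

*Proof.* Let $s=\frac12+8/\mathcal L+it$. We have $\omega(s')=\overline{\omega(s)}$, and for $t\asymp T$ the functional equation gives $F'/F(s')=-\overline{F'/F(s)}-d\mathcal L+O(1)$. By the residue theorem, up to a negligible error,
$$
2\pi\sum_\rho\omega(\rho)H(\rho)=\int_{T/2}^{2T}\Big(\frac{F'}F(s)\omega(s)H(s)+\overline{\frac{F'}F(s)\omega(s)}\,H(s')+(d\mathcal L+O(1))\,\omega(s')H(s')\Big)dt.\tag{12}
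$$

We claim that $H(s')=\overline{H(s)}+O_\epsilon(R(t)^4/\mathcal L)$. Write the functional equation of $G$ as $G(s')=X(s)\overline{G(s)}$. By Stirling's formula, $X(s)\ll1$ and $\frac d{dt}\log X(s)=-2i\mathcal L+O(1)$ for $t\asymp T$. Hence, for $|y|\le\mathcal L$,
$$
X(s+iy/\mathcal L)e^{iy}-X(s)e^{-iy}\ll|y|/\mathcal L .
$$
For larger $|y|$ the left side is $O(|y|)$. By (7),
$$
W(s)=\frac1{2\pi}\int G(s+iy/\mathcal L)e^{iy}\epsilon\Psi(i\epsilon y)\,dy,
$$
and $\Psi(i\epsilon y)$ is real. Therefore $\overline{G(s)}W(s')-G(s')\overline{W(s)}$ equals
$$
\frac{\overline{G(s)}}{2\pi}\int\overline{G(s+iy/\mathcal L)}\Big(X(s+iy/\mathcal L)e^{iy}-X(s)e^{-iy}\Big)\epsilon\Psi(i\epsilon y)\,dy .
$$
By (2) and (8) this is $\ll_\epsilon R^2A^2/\mathcal L$. Multiplying by $M(s')\overline{M(s)}\ll_\epsilon R^2/A^2$ proves the claim.

By the claim, (10) and (11), the right side of (12) is
$$
2\operatorname{Re}\int\frac{F'}F(s)\omega(s)H(s)\,dt+d\mathcal L\int\omega(s')H(s')\,dt+O_\epsilon(\Delta).
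$$
Move both lines of integration to real part $2$; a pole of $F$ makes a negligible contribution. Expand $(F'/F)GM$ and $GM$ as Dirichlet series, and integrate term by term. Since $WM$ has length at most $T^{1+4\epsilon}$, (1) shows that the terms beyond $T^2$ are negligible. We may thus replace $-F'/F$ by $D$ and $G$ by $G_2$, and the lemma follows. $\square$

Consider the first term in Lemma 4. By Lemma 3(i), $\langle G_2M,WM\rangle=[GM,WM]+o(1)$. By Lemma 2, this tends to
$$
\frac1{(2\pi i)^3}\iiint e^{w_1}\epsilon^3\Psi(\epsilon w_1)\Phi(\epsilon z)\Phi(\epsilon w_2)\frac{w_2(z+w_1)}{w_1(z+w_2)}\,dw_1\,dz\,dw_2,
$$
where all variables have real part $1$. Move $w_1$ to the far left, which (8) permits because $2\epsilon<1$. The only pole is at $w_1=0$, and $\Psi(0)=3$. Now rescale $z$ and $w_2$, and write $1/(z+w_2)=\int_0^\infty e^{-v(z+w_2)}dv$. We obtain
$$
\lim_{T\to\infty}\langle G_2M,WM\rangle=3\int_0^\infty\varphi'(v)^2\,dv\ge3 .\tag{13}
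$$
Note that the limit does not depend on $\epsilon$.

For the second term, put $P=1-G_{14\epsilon}M_\delta$. Its coefficients are supported on $(T^{14\epsilon},T^{4\delta}]$. By (4) and Cauchy's inequality, $Q=DG_2M$ satisfies the hypothesis of Lemma 3(ii). Hence
$$
\langle PQ,WM\rangle=-\Big[\frac{F'}FGM,WM\Big]+\Big[\frac{F'}FGMG_{14\epsilon}M_\delta,WM\Big]+o(1).
$$
By Lemma 2 this is $o(\mathcal L)$. Consequently
$$
\langle DG_2M,WM\rangle=\langle U,Y_\epsilon\rangle+o(\mathcal L),\tag{14}
$$
where, on the critical line,
$$
U=DG_2M_\delta,\qquad Y_\epsilon=W_\epsilon|M_\epsilon|^2\,\overline{G_{14\epsilon}} .
$$
The function $U$ is independent of $\epsilon$. By (3) we have $U\ll|D|R^2$, so (10) gives
$$
\langle U,U\rangle\ll\mathcal L^2 .\tag{15}
$$

**Lemma 5.** *For $0<\epsilon'\le\epsilon\le\delta/14$ we have, with an absolute implied constant,*
$$
\limsup_{T\to\infty}|\langle Y_\epsilon,Y_{\epsilon'}\rangle|\ll\frac{\epsilon'}\epsilon+e^{-1/(2\epsilon)} .
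$$

*Proof.* We have
$$
\langle Y_\epsilon,Y_{\epsilon'}\rangle=\langle W_\epsilon G_{14\epsilon'}M_\epsilon M_{\epsilon'},\ W_{\epsilon'}G_{14\epsilon}M_\epsilon M_{\epsilon'}\rangle,
$$
and Lemma 3(i) reduces this to its diagonal terms. Apply (7) to the eight factors, with variables $z_1,\dots,z_4,w_1,\dots,w_4$ in the order written. By Lemma 2, the limit is the integral of the eight kernels against
$$
\prod_{j=1}^4\Big(\frac{z_3+w_j}{z_1+w_j}\cdot\frac{z_4+w_j}{z_2+w_j}\Big)^{e_j},\qquad(e_j)=(1,1,-1,-1).\tag{16}
$$
We take $\operatorname{Re}z_1=0$ and $\operatorname{Re}w_1=1$. We give $z_3,w_2,w_3$ real part $1/\epsilon$, and $z_2,z_4,w_4$ real part $1/\epsilon'$. Now move $w_1$ to real part $-1/(2\epsilon)$. The only pole crossed is at $w_1=-z_1$.

Put
$$
N=1+\epsilon(|z_1|+|z_3|+|w_2|+|w_3|)+\epsilon'(|z_2|+|z_4|+|w_1|+|w_4|).
$$
By (8), the product of the kernels is $\ll\epsilon^4\epsilon'^4e^{\operatorname{Re}w_1}N^{-100}$.

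On the new contour, every $z_1+w_j$ and $z_3+w_j$ has modulus at least $1/(2\epsilon)$, while $|z_3-z_1|\le N/\epsilon$. Likewise, every $z_2+w_j$ and $z_4+w_j$ has modulus at least $1/(2\epsilon')$, while $|z_4-z_2|\le N/\epsilon'$. So each of the eight fractions in (16) is $O(N)$, as is its reciprocal. The new integral is therefore $O(e^{-1/(2\epsilon)})$.

In the residue, the fraction $(z_3+w_1)/(z_1+w_1)$ is replaced by $z_3-z_1\ll N/\epsilon$, and the other seven factors are still $O(N)$. The seven remaining integrations contribute $O(\epsilon^{-4}\epsilon'^{-3})$. Thus the residue term is $O(\epsilon'/\epsilon)$. $\square$

Let $J$ be a large integer, and put $\epsilon_j=2^{-j}\delta/14$ for $1\le j\le J$. If $|c_j|=1$ and $T$ is large in terms of $J$, then Lemma 5 shows that $\sum c_jY_{\epsilon_j}$ has norm $O(\sqrt J)$. Choosing the $c_j$ suitably and using (15), we find that
$$
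\sum_{j\le J}|\langle U,Y_{\epsilon_j}\rangle|\ll\mathcal L\sqrt J,
$$
with an implied constant independent of $J$. We fix $J$ so large that, for every large $T$, some $j\le J$ satisfies $|\langle U,Y_{\epsilon_j}\rangle|\le\frac12\mathcal L$. Take $\epsilon=\epsilon_j$. This depends on $T$, but lies in a fixed finite set. Lemma 4, (13) and (14) now give
$$
\Big|\sum_\rho\omega(\rho)H(\rho)\Big|\ge(3d-1+o(1))\frac{\Delta\mathcal L}{2\sqrt\pi}\gg T.\tag{17}
$$

Let $m_\rho$ be the multiplicity of $\rho$, and let $n(t)$ count, with multiplicity, the ordinates of zeros of $F$ within $1/\mathcal L$ of $t$. By (5) with $\alpha=8/\mathcal L$, and (10), we have $\mathbb E\,n(t)^4\ll1$. Using (11), we obtain
$$
\sum_{\rho\ \text{distinct}}m_\rho^2\,\omega(\rho)|H(\rho)|^2\ll1+\mathcal L\int_{T/2}^{2T}n(t)^2R(t)^8\,\omega(\tfrac12+it)\,dt\ll\Delta\mathcal L=T .
$$
Only zeros with $G(\rho)\ne0$ contribute to (17). By Cauchy's inequality, therefore,
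$$
\sum_{\substack{\rho\ \text{distinct}\\G(\rho)\ne0}}\omega(\rho)\gg T .
$$
Apply this with $T'$ in place of $T$, and integrate over $\frac54T\le T'\le\frac74T$. Each zero with ordinate in $[T,2T]$ contributes $O(T/\log T)$, and all the others together contribute $O(1)$. Hence $N(T;\Pi,g)\gg T\log T$, which is the Theorem. $\square$

## 4. The off-diagonal terms

It remains to prove Lemma 3. We need a shifted convolution estimate with some power saving and polynomial uniformity. We prove it by Jutila's circle method [10], along the lines of Harcos [6]. As usual $e(x)=e^{2\pi ix}$.

**Lemma 6.** *There is an absolute constant $C\ge2$ with the following property. Let $a_1,a_2\in[1,K]$ and $h_1,h_2\in[-K,K]$ be integers with $a_1h_2\ne a_2h_1$. If $X\ge4K$ and $I\subset[X,2X]$ is an interval, then*
$$
\sum_{n\in I}\lambda(a_1n+h_1)\overline{\lambda(a_2n+h_2)}\ll K^CX^{99/100}.
$$

*Proof.* We may assume that $X$ is large and $K\le X^{1/100}$, as the bound is otherwise trivial. Put $Y=X^{1/50}$. With an error $O(X^{1+o(1)}/Y)$, replace the indicator function of $I$ by $f^2$. Here $f$ is smooth and real, is supported in $[X/2,3X]$, has total variation $O(1)$, and satisfies $f^{(j)}\ll_j(Y/X)^j$. The sum becomes $\int_0^1S_1\overline{S_2}\,d\alpha$, where
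$$
S_i(\alpha)=\sum_n\lambda(a_in+h_i)f(n)e(n\alpha)=\frac1{a_i}\sum_{j\bmod a_i}\sum_k\lambda(k)f\Big(\frac{k-h_i}{a_i}\Big)e\Big(\frac{(k-h_i)(\alpha+j)}{a_i}\Big).
$$
Wilton's bound $\sum_{k\le x}\lambda(k)e(k\alpha)\ll\sqrt x\log2x$ (Theorem 5.3 of [8]) gives $S_i\ll(KX)^{1/2}\log X$.

Let $q$ be the level of $g$, and put $Q=X^{3/5}$. We use the moduli $c=c_0p$, where $c_0=qa_1a_2$ and $p\in[Q,2Q]$ is prime. The number of reduced fractions $r/c$ modulo $1$ is $\Sigma\gg Q^2/\log X$. Let $\tilde I(\alpha)$ be $X/(2\Sigma)$ times the number of these fractions within $1/X$ of $\alpha$. Jutila's lemma ([10], see also [6]) states that
$$
\int_0^1|1-\tilde I|^2\,d\alpha\ll(c_0Q)^{2+o(1)}X/\Sigma^2 .
$$
So inserting $\tilde I$ into our integral causes an error $O(K^3X^{9/10+o(1)})$. It now suffices to bound, for $|\beta|\le1/X$,
$$
\frac1\Sigma\sum_c\ \sum_{\substack{r\bmod c\\(r,c)=1}}S_1\Big(\frac rc+\beta\Big)\overline{S_2\Big(\frac rc+\beta\Big)} .\tag{18}
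$$

Put $m_i=a_ic$ and $f_i(k)=f((k-h_i)/a_i)\,e(\beta(k-h_i)/a_i)$. Then
$$
S_i\Big(\frac rc+\beta\Big)=\frac1{a_i}\sum_{\substack{r_i\bmod m_i\\r_i\equiv r\bmod c}}e\Big(-\frac{h_ir_i}{m_i}\Big)\sum_k\lambda(k)e\Big(\frac{kr_i}{m_i}\Big)f_i(k).
$$
Since $a_i\mid c$ we have $(r_i,m_i)=1$, and also $q\mid m_i$. Let $g$ have weight $k_0$ and character $\chi$. By the Voronoi formula (Theorem A.4 of [11]), the inner sum is
$$
\frac{2\pi i^{k_0}\overline{\chi(r_i)}}{m_i}\sum_{k\ge1}\lambda(k)e\Big(-\frac{k\overline{r_i}}{m_i}\Big)\int f_i(x)J_{k_0-1}\Big(\frac{4\pi\sqrt{kx}}{m_i}\Big)dx .
$$
Repeated integration by parts bounds the integral by $O(KX(1+kX/(m_iY)^2)^{-2})$. So the terms of this expression have absolute values summing to $\ll K^{O(1)}QY^2X^{o(1)}$.

Fix the two dual variables, and sum over $r_1$ and $r_2$. By the Chinese remainder theorem, the result is a sum of $O(K^{O(1)})$ bounded terms, multiplied by a Kloosterman sum modulo $p$. One argument of that Kloosterman sum is a unit multiple of $a_1h_2-a_2h_1$. This is non-zero modulo $p$, because $p>2K^2$. By Weil's bound, the Kloosterman sum is at most $2\sqrt p$ in modulus. Hence (18) is
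$$
\ll K^{O(1)}X^{o(1)}\,\Sigma^{-1}Q^{3/2}(QY^2)^2\ll K^{O(1)}X^{49/50+o(1)},
$$
which proves the lemma. $\square$

*Proof of Lemma 3.* Take $\delta=1/(2000(C+2))$ and $K=T^{5\delta}$. We expand the inner products by (1). A pair of integers $x,y$ receives the weight $(xy)^{-1/2}e^{-iTv-\Delta^2v^2/4}$, where $v=\log(x/y)$. Terms with $|v|>\mathcal L^2/T$ are negligible. When $x-y$ is fixed and $x\asymp y$, we have $dv/dy\ll|v|/y$. The weight is then $O(1/y)$, and its derivative is $O(\mathcal L/y^2)$. These bounds persist when the cutoffs $\varphi$ are included.

(i) The off-diagonal terms have $ak_1-bk_2=h$, where $a,b\le T^{3\delta}$, $T^{1-2\epsilon}\le k_2\le T^{1+2\epsilon}$, and we may suppose that $0<|h|\le T^{4\delta}$. Fix $a$, $b$ and $h$. The solutions, if there are any, are
$$
k_1=\frac b{(a,b)}n+h_1,\qquad k_2=\frac a{(a,b)}n+h_2,
$$
with $|h_1|,|h_2|\le K$ and $T^{1/2}\le n\le T^2$. The determinant of these two linear forms is $-h/(a,b)\ne0$. By Lemma 6 and partial summation, the sum over $n$ is $\ll K^CT^{-1/200+o(1)}$. Summing over $a$, $b$ and $h$ gives
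$$
O(T^{10\delta+5C\delta-1/200+o(1)})=o(1).
$$

(ii) The off-diagonal terms have $\ell k=mn+h$. Here $\ell\le T^{2\epsilon}$ comes from $M_\epsilon$, the variable $k$ comes from $W_\epsilon$, and we may suppose that $0<|h|\ll T^{4\epsilon}\mathcal L^2$. Split $m$ and $n$ into dyadic ranges $m\asymp X_1$ and $n\asymp X_2$. Then $X_1\gg T^{14\epsilon}$ and $X_2\gg T^{1-2\epsilon-4\delta}$. We are left with $T^{6\epsilon+o(1)}$ sums of the form
$$
S=\sum_{n}\beta_n\sum_{m}\alpha_m\,\overline{\lambda\Big(\frac{mn+h}\ell\Big)}f(mn),
$$
where $\lambda$ vanishes at non-integers, $f(y)\ll1/y$ and $f'(y)\ll\mathcal L/y^2$. By Cauchy's inequality,
$$
|S|^2\ll X_2T^{o(1)}\sum_{m_1,m_2}\Big|\sum_n\overline{\lambda\Big(\frac{m_1n+h}\ell\Big)}\lambda\Big(\frac{m_2n+h}\ell\Big)f(m_1n)\overline{f(m_2n)}\Big| .
$$
The terms with $m_1=m_2$ contribute $\ll T^{o(1)}/X_1$.

For $m_1\ne m_2$, write $n=\ell j+n_0$ with $0\le n_0<\ell$. Only those $n_0$ matter for which both $h_i=(m_in_0+h)/\ell$ are integers. The arguments of $\lambda$ are then $m_ij+h_i$, where $|h_i|\le K$, $j\ge T^{1/2}$, and
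$$
m_1h_2-m_2h_1=h(m_1-m_2)/\ell\ne0 .
$$
By Lemma 6 and partial summation, the sum over $n$ is $\ll(X_1X_2)^{-2}X_2K^CT^{-1/200+o(1)}$. These terms therefore contribute $\ll K^CT^{-1/200+o(1)}$ to $|S|^2$.

Altogether, the off-diagonal terms are
$$
\ll T^{6\epsilon+o(1)}\big(T^{-7\epsilon}+K^{C/2}T^{-1/400}\big)=o(1).\qquad\square
$$
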